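\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\wh}{\widehat}
\newcommand{\Id}{{\bf 1}}

\begin{document}
\title{Discrete Fourier restriction for the KdV curve below the ninth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured discrete restriction estimate for the curve $(n,n^3)$, with arbitrary square-summable coefficients, for every $p\geq 35/4$. The previous range was $p\geq10$, and $p\geq 9$ for bounded coefficients. We also lower the loss in the critical eighth moment to $N^{3/14+\e}$. The proof uses an $L^3$ estimate for trigonometric polynomials whose frequencies are chords of the curve.
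\end{abstract}

\maketitle

\section{Introduction}

For $p\geq2$, let $A_{p,N}$ be the least constant such that
\begin{equation}
\sum_{n=-N}^N|\wh f(n,n^3)|^2\leq A_{p,N}\|f\|_{p'}^2
\end{equation}
for all functions $f$ on $\T^2$. The discrete restriction conjecture for the KdV equation (see \cite{B,HL}) predicts that $A_{p,N}$ is bounded when $p<8$, and that
\begin{equation}\label{conj}
A_{p,N}\leq C_{p,\e}N^{1-\frac8p+\e}\qquad\text{when }p\geq 8.
\end{equation}
The exponent $1-8/p$ cannot be lowered. Bourgain \cite{B} proved $A_{6,N}\leq C_\e N^\e$. The bound (\ref{conj}) was obtained for $p\geq14$ by Hu and Li \cite{HL}, for $p\geq12$ by Lai and Ding \cite{LD}, and for $p\geq10$ by Hughes and Wooley \cite{HW}. Our main result is the following.

\begin{theorem}\label{main}
The estimate (\ref{conj}) holds for every $p\geq35/4$. For smaller $p$,
\begin{equation}
A_{p,N}\leq C_\e
\begin{cases}
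N^{\frac37-\frac3p+\e}&\text{if }\ 7\leq p\leq 35/4,\\
N^\e&\text{if }\ 2\leq p\leq7.
\end{cases}
\end{equation}
\end{theorem}

By duality $A_{p,N}=K_{p,N}^2$, where $K_{p,N}$ is the best constant in the periodic Strichartz inequality
\begin{equation}\label{Stri}
\Big\|\sum_{n=-N}^Na_ne^{2\pi i(nx+n^3t)}\Big\|_{L^p(\T^2)}\leq K_{p,N}\|a\|_{2}.
\end{equation}
At the critical exponent Theorem \ref{main} gives
\begin{equation}\label{eight}
K_{8,N}^8\leq C_\e N^{\frac3{14}+\e}.
\end{equation}
Interpolation between the sixth and tenth moments gives $1/2$ in place of $3/14$, and Lai and Wu \cite{LW} recently reached $1/2-1/47500$. For $a_n=1$, Wooley \cite{W} proved the sharp ninth moment, and the eighth moment with loss $N^{1/3+\e}$. Maldague \cite{M} extended the ninth moment to bounded coefficients, with the bound $N^{9/2+\e}\|a\|_2\|a\|_\infty^8$. Theorem \ref{main} contains all these estimates.

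We deduce it from bounds for level sets. Write $z=(x,t)$, $e(u)=e^{2\pi iu}$ and $\gamma(n)=(n,n^3)$, and put
\begin{equation}
F(z)=\sum_{n=1}^Na_ne(\gamma(n)\cdot z),\qquad E_\lambda=\{z\in\T^2:|F(z)|>\lambda\}.
\end{equation}

\begin{theorem}\label{level}
Let $\|a\|_2=1$. For every $\lambda>0$,
\begin{equation}\label{lev1}
|E_\lambda|\leq C_\e N^\e\lambda^{-7}.
\end{equation}
If $\sigma>3/14$ and $\lambda\geq N^\sigma$, then
\begin{equation}\label{lev2}
|E_\lambda|\leq C_{\e,\sigma}N^\e\big(\lambda^{-8}+N\lambda^{-12}\big).
\end{equation}
\end{theorem}

In particular the conjectured bound $N^\e\lambda^{-8}$ holds for $\lambda\geq N^{1/4}$. A version of this last statement with $\ell^4$ coefficients was proved in \cite{M}.

The main tool concerns \emph{chord polynomials}, by which we mean the sums
\begin{equation}
B(z)=\sum_{\substack{1\leq n,m\leq N\\ n\neq m}}b_{n,m}\,e\big((\gamma(n)-\gamma(m))\cdot z\big)
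\end{equation}
with arbitrary complex $b_{n,m}$.

\begin{theorem}\label{chord}
Every chord polynomial satisfies $\|B\|_3\leq C_\e N^\e\|B\|_2$.
\end{theorem}

Curvature alone cannot give this, since the chords of the parabola with $n+m$ fixed form an arithmetic progression. We use two arithmetic properties of the cubic chords. A certain polynomial takes square values on them, which leads to Theorem \ref{chord}. Their first coordinate also divides the second, which gives the further gain in (\ref{lev2}).

Several ideas come from earlier work. Passing from large values to the off-diagonal part of a square function is the high-low method of Guth, Maldague and Wang \cite{GMW}, used with residue classes by Guo, Li and Yung \cite{GLY}. Maldague \cite{M} applies that method to the cubic curve and also studies horizontal slices. Divisibility of chords is exploited in \cite{LW}. The multiplier in Section \ref{secchord} comes from Heath-Brown's square sieve \cite{HB}. The end of Section \ref{secexp} adapts the polynomial method for ill-distributed sets of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Wa}.

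We do not settle the whole conjecture. The range $7<p<35/4$ remains open, and we do not remove the factor $N^\e$ for $p\leq 7$.

\section{Proof of Theorems \ref{main} and \ref{level}}

We write $X\lesssim Y$ for $X\leq CY$, and $X\lessapprox Y$ if $X\leq C_\e N^\e Y$ for every $\e>0$. Constants may depend on fixed exponents, and $N$ is taken large in terms of them. The divisor bound is used freely. Let
$$
Z_q=\{w\in\T^2:qw=0\},\qquad \Pi_qu(z)=q^{-2}\sum_{w\in Z_q}u(z+w).
$$
Thus $\Pi_q$ is the orthogonal projection onto the frequencies in $q\Z^2$. A chord has the form
\begin{equation}\label{hky}
\gamma(n)-\gamma(m)=(h,hk),\qquad k=n^2+nm+m^2=\tfrac14(h^2+3y^2),
\end{equation}
where $h=n-m$ and $y=n+m$. Since $y>0$, the chord determines $n$ and $m$. It lies in $q\Z^2$ exactly when $q\mid h$.

Besides Theorem \ref{chord}, we need the following proposition, which is proved in Section \ref{seclarge}.

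\begin{proposition}\label{large}
Fix $\kappa>0$ and put $R=N^\kappa$. Let $H\leq2N$ be a power of two, let $L\geq1$, and let $B$ be a chord polynomial with $\|B\|_2\leq1$. Suppose that every frequency $(h,hk)$ of $B$ has $H/2<|h|\leq H$, and that $|h|$ is the product of an integer
\begin{equation}\label{dsmall}
1\leq d\leq\frac{L^6}{343H^2R^3}
\end{equation}
and of positive integers not exceeding $R$. Then
$$
|\{|B|\geq L\}|\lessapprox L^{-4}+R^2HL^{-6}.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{level}]
We may assume $10\leq\lambda\leq N^{1/2}$. Let $F_{q,r}$ be the part of $F$ with $n\equiv r\pmod q$. Then
$$
\sum_{r\bmod q}|F_{q,r}|^2=1+G_q,
$$
where $G_q$ is the chord polynomial with coefficients $a_n\overline{a_m}\,\Id_{q\mid n-m}$. It is invariant under $Z_q$, and $\sum_q\|G_q\|_2^2\lessapprox1$ by the divisor bound. Since $|F|^2\leq q(1+G_q)$,
\begin{equation}\label{pos}
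G_q\geq1\ \text{ on }E_\lambda\quad\text{for every }q\leq\lambda^2/2.
\end{equation}

Choose a prime $q\in[\lambda^2/4,\lambda^2/2]$ with $\|G_q\|_2^2\lessapprox\lambda^{-2}$. For $w\in Z_q$ we have $F(z+w)=\sum_rF_{q,r}(z)e(\gamma(r)\cdot w)$. Modulo $q$, the sum $\gamma(r)+\gamma(r')$ determines the unordered pair $\{r,r'\}$ unless $r+r'\equiv0$. Hence
$$
\Pi_q|F|^4\leq2(1+G_q)^2+\Big|\sum_rF_{q,r}F_{q,-r}\Big|^2\leq3(1+G_q)^2.
$$
Integrate over the $Z_q$-invariant set $\{G_q\geq1\}$. By (\ref{pos}) and Theorem \ref{chord},
$$
\lambda^4|E_\lambda|\leq12\|G_q\|_3^3\lessapprox\lambda^{-3}.
$$
This is (\ref{lev1}).

For (\ref{lev2}), fix $0<\kappa\leq\sigma-3/14$ and put $R=N^\kappa$, so that $\lambda^{14}\geq N^3R^{14}$. Let $\nu=\lceil1/\kappa\rceil$ and $U=(\lambda^2/2)^{1/\nu}\leq R$, and set
$$
G=\sum_{U/2\leq q_1,\dots,q_\nu\leq U}G_{q_1\cdots q_\nu}.
$$
By (\ref{pos}), $G\gtrsim\lambda^2$ on $E_\lambda$. By the divisor bound, $\|G\|_2\lessapprox1$. Split $G$ into $O(\log N)$ pieces $G^H$ according to the dyadic range $H/2<|h|\leq H$. Each piece has $\|G^H\|_2\leq R^{1/2}$, and at each point of $E_\lambda$ some piece has modulus at least $\lambda^2R^{-1/2}$.

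Apply Proposition \ref{large} with $B=R^{-1/2}G^H$ and $L=\lambda^2/R$. Every $h$ that occurs has the form $\pm dq_1\cdots q_\nu$ with $d\leq2^{\nu+1}H\lambda^{-2}$. So (\ref{dsmall}) holds as soon as $\lambda^{14}\geq343\cdot2^{\nu+1}H^3R^9$, which is the case. We obtain
$$
|E_\lambda|\lessapprox R^4\lambda^{-8}+R^8N\lambda^{-12}.
$$
As $\kappa$ may be taken arbitrarily small, (\ref{lev2}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\gamma$ is odd, it suffices to prove (\ref{Stri}) for $F$, with $\|a\|_2=1$. We have $\|F\|_\infty\leq N^{1/2}$, so (\ref{lev1}) gives $\|F\|_7\lessapprox1$. Next use (\ref{lev1}) for $\lambda<N^\sigma$ and (\ref{lev2}) for $\lambda\geq N^\sigma$. This gives
$$
\int_{\T^2}|F|^{35/4}\lessapprox N^{7\sigma/4}+N^{3/8}+N^{1-13\sigma/4}.
$$
The last exponent is less than $17/56<3/8$. Letting $\sigma$ decrease to $3/14$, we get the bound $N^{3/8+\e}$, which is (\ref{conj}) at $p=35/4$. The other exponents follow from H\"older's inequality and the bound for $\|F\|_\infty$.
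\end{proof}

\section{An estimate for Hua's mean value}

For a set of integers $A\subset[-N,N]$, let $S(A)$ count the solutions in $A^8$ of
$$
n_1+\dots+n_4=m_1+\dots+m_4,\qquad n_1^3+\dots+n_4^3=m_1^3+\dots+m_4^3.
$$
For the full interval the expected bound is $N^{4+\e}$ (see \cite{HL}), and Wooley \cite{W} proved $N^{13/3+\e}$. Taking $a=\Id_A$ in (\ref{Stri}) and using (\ref{eight}), we get the following.

\begin{corollary}
For every $A$ we have $S(A)\leq C_\e N^{3/14+\e}|A|^4$. For the full interval the number of solutions is $O_\e(N^{59/14+\e})$.
\end{corollary}

\section{Two lemmas}

Put $M=N^5$. For $j=1,2$, divide $\T^j$ into half-open cubes of side $1/M$, called \emph{cells}. A \emph{grid set} is a union of cells. A chord polynomial with $\|B\|_2\leq2$ has $\|B\|_\infty\leq2N$ and $\|\nabla B\|_\infty\lesssim N^4$, so it varies by $O(1/N)$ on each cell. On $\T$, the symbol $\Pi_q$ denotes the average over translations by multiples of $1/q$.

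\begin{lemma}\label{spec}
Every grid set $E\subset\T^j$ satisfies
\begin{equation}\label{tail}
\sum_{|\xi|_\infty>NM}|\wh{\Id_E}(\xi)|^2\lesssim\frac{|E|}N
\end{equation}
and
\begin{equation}\label{gap}
\sum_{q\leq2N}\big\|\Pi_q\Id_E-|E|\big\|_2^2\lessapprox|E|.
\end{equation}
\end{lemma}

\begin{proof}
If $|w|_\infty\leq1/(NM)$, then $\|\Id_E(\cdot+w)-\Id_E\|_2^2\lesssim|E|/N$, as one sees cell by cell. For $|\xi|_\infty>NM$, the mean of $|e(\xi\cdot w)-1|^2$ over these $w$ is at least $1$. This proves (\ref{tail}).

The left side of (\ref{gap}) equals $\sum_{\xi\neq0}|\wh{\Id_E}(\xi)|^2\,\#\{q\leq2N:\xi\in q\Z^j\}$. Use the divisor bound for $|\xi|_\infty\leq NM$ and (\ref{tail}) for the other $\xi$.
\end{proof}

For a primitive vector $\eta\in\Z^2$, let $\Gamma_\eta=\{z\in\T^2:\eta\cdot z=0\}$. This is a circle, parametrized by $u\mapsto u(\eta_2,-\eta_1)$, and we give its cosets their normalized measure. When $\eta_1=0$ the cosets are the horizontal circles.

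\begin{lemma}\label{lines}
Let $B=\sum_he(hx)b_h(t)$ be a chord polynomial.
\begin{enumerate}
\item[(a)] Each $b_h$ has period $1/|h|$, and $\|b_h\|_4\lessapprox\|b_h\|_2$. Consequently $\|B\|_{L^4_tL^2_x}\lessapprox\|B\|_2$.
\item[(b)] If $\eta_1\neq0$ and $|\eta|_\infty\leq2NM$, then the mean of $|B|^2$ on any coset of $\Gamma_\eta$ is $\lessapprox\|B\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{hky}), the frequencies of $b_h$ are the multiples $hk=h(h^2+3y^2)/4$ of $h$. A nonzero integer has $\lessapprox1$ representations as $y^2-y'^2$ with $y,y'\leq 2N$, which gives the $L^4$ bound. Minkowski's inequality, applied to $\sum_h|b_h|^2$ in $L^2$, completes (a).

On a coset of $\Gamma_\eta$, the chord $(h,hk)$ becomes the frequency $c=h(\eta_2-\eta_1k)$. If $c\neq0$, then $h\mid c$, and $h$ determines $k$. If $c=0$, then $k$ is fixed, and $n^2+nm+m^2=k$ has $\lessapprox1$ solutions. So each $c$ comes from $\lessapprox1$ chords, and (b) follows.
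\end{proof}

\section{Proof of Proposition \ref{large}}\label{seclarge}

We may assume that $\{|B|\geq L\}$ is nonempty. Let $T_0\subset\T$ be the union of the cells meeting its projection to the $t$-axis. Let $E_0$ be the union of the cells in $\T\times T_0$ that meet $\{|B|\geq L/3\}$. Then $E_0\supset\{|B|\geq L\}$, and $|B|\geq L/4$ on $E_0$.

For $t\in T_0$ we have $\max_x|B(x,t)|\geq2L/3$. By Bernstein's inequality, $|B(x,t)|\geq L/3$ within distance $1/(4\pi H)$ of a maximum point. Thus every nonempty horizontal slice of $E_0$ has measure at least $1/(7H)$. Sorting the slices dyadically, we find a grid set $T\subset T_0$ and a number $\rho\geq1/(7H)$ such that $E=E_0\cap(\T\times T)$ satisfies
\begin{equation}
\rho\leq|E_t|<2\rho\quad(t\in T),\qquad|\{|B|\geq L\}|\lessapprox|E|.
\end{equation}
Here $E_t$ is the slice at height $t$. Put
$$
\mu=|E|,\qquad g=\Id_EB/|B|,\qquad\tau_q=\Pi_q\Id_T.
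$$
Then $\rho|T|\leq\mu$ and $L\mu/4\leq\langle B,g\rangle$. We distinguish two cases:
\begin{gather}
L^2\rho\geq R;\label{case1}\\
L^2\rho<R.\label{case2}
\end{gather}

\subsection{Case (\ref{case1})}
Write $B=\sum_he(hx)b_h(t)$ and $g_h(t)=\int g(x,t)e(-hx)\,dx$. The functions $g_h$ are supported in $T$, and
$$
\sum_h\|g_h\|_2^2\leq\mu,\qquad\|g_h\|_2^2\leq4\rho^2|T|.
$$
By Cauchy--Schwarz, $|\Pi_{|h|}g_h|\leq(\Pi_{|h|}|g_h|^2)^{1/2}\tau_{|h|}^{1/2}$. H\"older's inequality then gives
$$
\|\Pi_{|h|}g_h\|_{4/3}\leq\|g_h\|_2\|\tau_{|h|}\|_2^{1/2}.
$$
We have $\langle b_h,g_h\rangle=\langle b_h,\Pi_{|h|}g_h\rangle$. So Lemma \ref{lines}(a) and (\ref{gap}) yield
\begin{align*}
L^2\mu^2&\lessapprox\sum_{0<|h|\leq H}\|g_h\|_2^2\,\|\tau_{|h|}\|_2\\
&\leq\mu|T|+\Big(\sum_h\|g_h\|_2^4\Big)^{1/2}\Big(\sum_{0<|h|\leq H}\big\|\tau_{|h|}-|T|\big\|_2^2\Big)^{1/2}\\
&\lessapprox\mu|T|+\rho|T|\mu^{1/2}\leq\mu^2/\rho+\mu^{3/2}.
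\end{align*}
By (\ref{case1}) the first term can be absorbed, and $\mu\lessapprox L^{-4}$.

\subsection{Case (\ref{case2})}
Set
$$
Q=\frac{\rho L^6}{49HR^3}.
$$
From (\ref{case2}) and $\rho\geq1/(7H)$ we get $L^2<7RH$. Therefore
\begin{equation}\label{Qsize}
Q\rho\leq\frac17,\qquad\frac{L^6}{343H^2R^3}\leq Q\leq H.
\end{equation}
Every $h$ occurring in $B$ has a divisor in $[Q/R,Q]$. To find it, start from $d\leq Q$ and multiply in the remaining factors one at a time, stopping at the last product that does not exceed $Q$. Either that product is $|h|>Q/2$, or the next factor takes it past $Q$.

Assign one such divisor $q$ to each $h$. This gives $B=\sum_qB_q$, where $q$ ranges over $[Q/R,Q]$, the $B_q$ are orthogonal chord polynomials, and $\Pi_qB_q=B_q$. By Theorem \ref{chord}, $\sum_q\|B_q\|_3^2\lessapprox1$.

Let $\mathsf F_H$ be the Fej\'er kernel, with Fourier coefficients $(1-|h|/H)_+$. Convolution in $x$ with $2\mathsf F_{2H}-\mathsf F_H$ fixes each $B_q$. Let $W$ be the convolution in $x$ of $\Id_E$ with $2\mathsf F_{2H}+\mathsf F_H$. Then $|\langle B_q,g\rangle|\leq\|B_q\|_3\|\Pi_qW\|_{3/2}$, so
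\begin{equation}\label{dual}
L^2\mu^2\lessapprox\sum_q\|\Pi_qW\|_{3/2}^2.
\end{equation}

Let $X_q(x,t)=q^{-1}\sum_{b\bmod q}W(x+b/q,t)$. This function is supported in $\T\times T$, and $\Pi_qW$ is its average over the translations $t\mapsto t+a/q$. Apply H\"older's inequality to that average and integrate. We find
$$
\int(\Pi_qW)^{3/2}\leq\int X_q^{3/2}\tau_q^{1/2}\leq(u_qv_q)^{1/2},\qquad u_q=\int X_q^2,\quad v_q=\int X_q\tau_q.
$$
Hence (\ref{dual}) and another application of H\"older's inequality give
\begin{equation}\label{uv}
L^6\mu^6\lessapprox\Big(\max_qu_q\Big)\Big(\sum_qu_q\Big)\Big(\sum_qv_q\Big)^2.
\end{equation}

The $x$-frequencies of $X_q$ are multiples of $q$ of size less than $2H$, and the coefficient at $h$ is at most $3|\wh{\Id_{E_t}}(h)|\leq6\rho$ in modulus. Thus $X_q\lesssim\rho H/q$. Since $\int X_q=3\mu$,
$$
u_q\lesssim R\rho H\mu/Q.
$$
Parseval's identity in $x$, the divisor bound for $h\neq0$ and (\ref{Qsize}) give
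$$
\sum_qu_q\lessapprox\mu+Q\rho\mu\lesssim\mu.
$$
Finally $v_q\leq6\rho\int\Id_T\tau_q=6\rho\|\tau_q\|_2^2$, so by (\ref{gap}),
$$
\sum_qv_q\lessapprox\rho(|T|+Q|T|^2)\leq\mu(1+Q\mu/\rho).
$$
Inserting these three bounds in (\ref{uv}), we arrive at
$$
L^6\mu^2\lessapprox\frac{R\rho H}Q+\frac{RHQ}\rho\,\mu^2=\frac{49R^4H^2}{L^6}+\frac{L^6\mu^2}{49R^2}.
$$
The last term can be absorbed. Therefore $\mu\lessapprox R^2HL^{-6}$, and Proposition \ref{large} is proved. \qed

\section{Proof of Theorem \ref{chord}}\label{secchord}

Fix $0<\kappa\leq1/4$ and put $P=N^\kappa$. Let $\cP$ be the set of primes in $[P,2P]$, so that $P\lessapprox\#\cP\leq P$. We write $\E_\ell$ for the average over $\ell\in\cP$. For a measurable set $E\subset\T^2$, define
\begin{equation}
\cD(E)=\E_\ell\int_E\min(1,P\,\Pi_\ell\Id_E).
\end{equation}
This quantity increases with $E$, and $\cD(E)\leq|E|$. It is comparable to $|E|$ when the coset $z+Z_\ell$ through a typical point of $E$ contains $\gtrsim\ell$ points of $E$, as happens for a thin strip.

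Call a grid set \emph{sparse} if it has measure at most $P^{-5}$ on every coset of every $\Gamma_\eta$ with $|\eta|_\infty\leq2NM$. A sparse set has $|E|\leq P^{-5}$, and its grid subsets are sparse. The proof of the next proposition is postponed to Section \ref{secexp}.

\begin{proposition}\label{expand}
There is $\delta=\delta(\kappa)>0$ such that, for large $N$, every sparse set satisfies $\cD(E)\leq P^{-\delta}|E|$.
\end{proposition}

The number $\delta$ is very small, but any positive value will do, because it is used only to absorb a term.

Put $\Delta(\xi)=3\xi_1(4\xi_2-\xi_1^3)$. By (\ref{hky}), every chord satisfies
\begin{equation}\label{square}
\Delta(h,hk)=(3hy)^2\neq0.
\end{equation}
Let $\chi_\ell$ be the Legendre symbol modulo $\ell$. Let $\cS_\ell$ be the Fourier multiplier with symbol $\chi_\ell(\Delta(\xi))$, and let $\cS=\E_\ell\cS_\ell$.

\begin{lemma}\label{kernel}
For every bounded function $u$ we have, pointwise,
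$$
|\cS_\ell u|\leq6P\,\Pi_\ell|u|,\qquad\Pi_\ell|\cS_\ell u|^2\leq\Pi_\ell|u|^2.
$$
\end{lemma}

\begin{proof}
We have $\cS_\ell u(z)=\sum_{w\in Z_\ell}\varphi(w)u(z+w)$, where
$$
\varphi(b/\ell,a/\ell)=\ell^{-2}\sum_{\xi_1,\xi_2\bmod\ell}\chi_\ell(3\xi_1)\chi_\ell(4\xi_2-\xi_1^3)\,e\Big(-\frac{b\xi_1+a\xi_2}\ell\Big).
$$
The sum over $\xi_2$ vanishes if $\ell\mid a$. Otherwise it equals $e(-\bar4a\xi_1^3/\ell)$ times a Gauss sum of modulus $\sqrt\ell$ that does not depend on $\xi_1$. Here $\bar 4$ is the inverse of $4$ modulo $\ell$. Weil's bound \cite[Chapter II, Theorem 2G]{S} gives
$$
\Big|\sum_{v\bmod\ell}\chi_\ell(v)e(f(v)/\ell)\Big|\leq3\sqrt\ell
$$
for every polynomial $f$ of degree three modulo $\ell>3$. Hence $|\varphi|\leq3/\ell$, which is the first assertion. The second is Plancherel's theorem on $Z_\ell$.
\end{proof}

\begin{lemma}\label{bil}
Let $2<s<3$. There is $c=c(\kappa,s)>0$ with the following property. If $E$ is sparse, $D$ is a grid set with $|D|\leq1/P$, and $|g|\leq\Id_E$, $|u|\leq\Id_D$, then
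$$
|\langle\cS u,g\rangle|\lessapprox P^{-c}|E|^{1-1/s}|D|^{1/s}.
$$
\end{lemma}

\begin{proof}
Write $\alpha=\Pi_\ell\Id_E$ and $\omega=\Pi_\ell\Id_D$. By Lemma \ref{kernel}, applied on each coset of $Z_\ell$,
$$
|\langle\cS u,g\rangle|\leq I:=\E_\ell\int\min\big(6P\alpha\omega,(\alpha\omega)^{1/2}\big).
$$
By (\ref{gap}), $\E_\ell\int\omega^2\lessapprox|D|/P$. The minimum is at most $(6P)^{1/3}(\alpha\omega)^{2/3}$, so H\"older's inequality gives
\begin{equation}\label{I3}
I\lessapprox|E|^{2/3}|D|^{1/3}.
\end{equation}
Considering $P\alpha\leq1$ and $P\alpha>1$ separately, we see that the minimum is also at most
$$
6\big(\alpha\min(1,P\alpha)\big)^{1/2}(\omega+P\omega^2)^{1/2}.
$$
Moreover $\E_\ell\int\alpha\min(1,P\alpha)=\cD(E)$. By Cauchy--Schwarz and Proposition \ref{expand},
\begin{equation}\label{I2}
I\lessapprox P^{-\delta/2}|E|^{1/2}|D|^{1/2}.
\end{equation}
A weighted geometric mean of (\ref{I3}) and (\ref{I2}) proves the lemma.
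\end{proof}

We can now prove Theorem \ref{chord}. Fix $2<s<3$. Let $\mathfrak M$ be the supremum of $\lambda|\{|B|>\lambda\}|^{1/s}$ over all $\lambda>0$ and all chord polynomials with $\|B\|_2\leq1$. It is at most $N$. We claim that
\begin{equation}\label{claim}
\mathfrak M\leq P^{20}\qquad\text{for large }N.
\end{equation}

Suppose not, and choose $B,\lambda$ with $\lambda|\{|B|>\lambda\}|^{1/s}\geq\mathfrak M/2$. Then $\lambda\geq P^{20}/2$. Let $E_1$ be the union of the cells meeting $\{|B|>\lambda\}$. We have $|B|\geq\lambda/2$ on $E_1$, and $|E_1|\geq\lambda^{-3}$.

By Lemma \ref{lines}(a), the set of $t$ for which the slice of $E_1$ has measure greater than $P^{-5}$ has measure $\lessapprox P^{10}\lambda^{-4}$. This is $o(|E_1|)$. Remove those slices and call the remaining grid set $E$. Then
\begin{equation}\label{near}
\mathfrak M\leq4\lambda|E|^{1/s}.
\end{equation}
By Lemma \ref{lines}(b), $E$ has measure $\lessapprox\lambda^{-2}$ on the cosets of $\Gamma_\eta$ whenever $\eta_1\neq0$ and $|\eta|_\infty\leq2NM$. Hence $E$ is sparse.

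By (\ref{square}), the symbol of $\cS$ at a chord is the proportion of primes in $\cP$ that do not divide $3hy$. This is at least $1/2$. So $B=\cS B'$ for a chord polynomial $B'$ with $\|B'\|_2\leq2$.

For $j\geq0$ let $\lambda_j=2^jP^2$, and let $D_j$ be the union of the cells on which $\sup|B'|\in(\lambda_j,2\lambda_j]$. Only $O(\log N)$ of these sets are nonempty. On $D_j$ we have $|B'|>\lambda_j/2$. By Chebyshev's inequality and the definition of $\mathfrak M$,
$$
|D_j|\leq1/P,\qquad\lambda_j|D_j|^{1/s}\leq4\mathfrak M.
$$
Outside $\bigcup_jD_j$ we have $|B'|\leq P^2$. By Lemma \ref{kernel}, that part of $B'$ contributes at most $6P^3\leq\lambda/4$ to $\cS B'$ at every point. Take $g=\Id_EB/|B|$. Since $\langle\cS B',g\rangle\geq\lambda|E|/2$, Lemma \ref{bil} gives
$$
\frac{\lambda|E|}4\leq\sum_j|\langle\cS(B'\Id_{D_j}),g\rangle|\lessapprox P^{-c}\,\mathfrak M\,|E|^{1-1/s}.
$$
Together with (\ref{near}) this says $\mathfrak M\lessapprox P^{-c}\mathfrak M$, which is false for large $N$. This proves (\ref{claim}).

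If $\|B\|_2\leq1$, then $\|B\|_\infty\leq N$, and so
$$
\|B\|_3^3\leq3\mathfrak M^s\int_0^N\lambda^{2-s}\,d\lambda\lesssim N^{60\kappa+3-s}.
$$
Taking $\kappa$ small and $s$ close to $3$ gives Theorem \ref{chord}. \qed

\section{Proof of Proposition \ref{expand}}\label{secexp}

We show that a counterexample contains a much smaller one.

\begin{lemma}\label{step}
Fix $0<\delta\leq1/400$, put $\beta=P^{-\delta}$, and let $N$ be large in terms of $\kappa$ and $\delta$. If $E$ is sparse and $\cD(E)>\beta|E|$, then there is a grid set $E'\subset E$ with
$$
|E'|\leq P^{-1/20}|E|,\qquad\cD(E')>\beta^{20}|E'|.
$$
\end{lemma}

To deduce Proposition \ref{expand}, fix an integer $j>200/\kappa$ and take $\delta=20^{-j}/400$. If a sparse set had $\cD(E)>P^{-\delta}|E|$, then $j$ applications of the lemma would produce a nonempty grid set of measure at most $P^{-j/20}<N^{-10}$. That is less than the measure of one cell, a contradiction.

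The rest of the paper proves Lemma \ref{step}. The candidates for $E'$ are the sets $E\cap(E-w)$ with $w\in Z_\ell$, rounded to the grid. If none of them works, the spectrum of a slight enlargement of $E$ is poorly distributed modulo many primes. It then puts substantial mass on an algebraic curve, and this contradicts sparseness.

\subsection{Selecting primes}
Let $E^+$ be the union of the nine translates of $E$ by $\{0,\pm1/M\}^2$, and write $\alpha_q=\Pi_q\Id_E$. Since $|E^+|\leq9|E|\leq9P^{-5}$, (\ref{gap}) gives
\begin{equation}\label{two}
\E_\ell\|\Pi_\ell\Id_{E^+}\|_2^2\lessapprox\frac{|E|}P,\qquad
\E_{\ell,\ell'}\Id_{\ell\neq\ell'}\|\alpha_{\ell\ell'}\|_2^2\lessapprox\frac{|E|}{P^2}.
\end{equation}
Let $\cP'$ be the set of $\ell\in\cP$ with
\begin{equation}\label{good}
\|\Pi_\ell\Id_{E^+}\|_2^2\leq\beta^{-2}|E|/P.
\end{equation}
Say that $\ell$ is \emph{active} at $z\in E$ if $\ell\in\cP'$ and
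$$
\frac\beta{4P}\leq\alpha_\ell(z)\leq\frac1{\beta^2P}.
$$

Choose $z\in E$ and $\ell,\ell'\in\cP$ independently and uniformly. Since $\cD(E)>\beta|E|$, the lower bound on $\alpha_\ell(z)$ holds with probability at least $3\beta/4$. Note that $\int_E\alpha_q=\|\alpha_q\|_2^2$. By (\ref{two}) and Markov's inequality, each of the other two conditions fails with probability $\lessapprox\beta^2$. Thus $\ell$ is active with probability at least $\beta/2$. By Cauchy--Schwarz, $\ell$ and $\ell'$ are both active with probability at least $\beta^2/4$.

For $\ell\neq\ell'$, let $E_{\ell,\ell'}$ be the set of $z\in E$ at which both primes are active and
\begin{equation}\label{upper}
\alpha_{\ell\ell'}(z)\leq\beta^{-3}P^{-2}.
\end{equation}
Let $E_{\ell,\ell}$ be empty. The probability that $\ell=\ell'$ or that (\ref{upper}) fails is $\lessapprox\beta^3$, by (\ref{two}). Therefore
\begin{equation}\label{many}
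\E_{\ell,\ell'}|E_{\ell,\ell'}|\geq\beta^2|E|/8.
\end{equation}

\subsection{Counting rectangles}
Fix $\ell\neq\ell'$, let $u$ be the indicator of $E_{\ell,\ell'}$, and put
$$
\mathcal R_{\ell,\ell'}=\int_{\T^2}\E_{w\in Z_\ell}\E_{w'\in Z_{\ell'}}\,u(z)u(z+w)u(z+w')u(z+w+w')\,dz.
$$
Also put $\mathcal R_{\ell,\ell}=0$. Identify a coset of $Z_{\ell\ell'}$ with $Z_\ell\times Z_{\ell'}$. Let $\bar u$ and $\alpha$ be the means of $u$ and $\Id_E$ on this coset.

The functions $\alpha_\ell$ and $\alpha_{\ell'}$ each depend on only one of the two coordinates, and each has mean $\alpha$. Hence $u$ is supported in a product of two sets, each of density at most $4P\alpha/\beta$. By two applications of Cauchy--Schwarz, the mean over the coset of the integrand in $\mathcal R_{\ell,\ell'}$ is at least
$$
\bar u^4\Big(\frac\beta{4P\alpha}\Big)^4\gtrsim\frac{\beta^7}{P^2}\cdot\frac{\bar u^4}{\alpha^3}
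$$
whenever $\bar u>0$. In the last step we used (\ref{upper}). Now average over cosets and primes. H\"older's inequality and (\ref{many}) give
\begin{equation}\label{rect}
\E_{\ell,\ell'}\mathcal R_{\ell,\ell'}\gtrsim\frac{\beta^7}{P^2}\cdot\frac{(\beta^2|E|)^4}{|E|^3}=\frac{\beta^{15}|E|}{P^2}.
\end{equation}

Write $E^w=E\cap(E-w)$. If $u(z)u(z+w)\neq0$, then $\ell\in\cP'$ and $z\in E^w$. Moreover
$$
\E_{w'}u(z+w')u(z+w+w')\leq\Pi_{\ell'}\Id_{E^w}(z)\leq\alpha_{\ell'}(z)\leq\beta^{-2}P^{-1}.
$$
The left side is therefore at most $\beta^{-2}P^{-1}\min(1,P\,\Pi_{\ell'}\Id_{E^w}(z))$. So (\ref{rect}) implies
\begin{equation}\label{inherit}
\E_\ell\,\Id_{\cP'}(\ell)\,\E_{w\in Z_\ell}\cD(E^w)\gtrsim\beta^{17}|E|/P.
\end{equation}

Let $\widetilde E^w$ be the union of the cells that meet $E^w$. It is contained in $E\cap(E^+-w)$. Hence
$$
\cD(E^w)\leq\cD(\widetilde E^w)\leq|\widetilde E^w|\leq\phi(w),\qquad\phi(w):=|E^+\cap(E^+-w)|.
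$$
Assume from now on that no $\widetilde E^w$ satisfies the conclusion of Lemma \ref{step}. For each $w$, either $\cD(\widetilde E^w)\leq\beta^{20}|\widetilde E^w|$ or $\phi(w)>P^{-1/20}|E|$. In both cases
$$
\cD(E^w)\leq\beta^{20}\phi(w)+P^{1/20}\phi(w)^2/|E|.
$$
Since $\E_{w\in Z_\ell}\phi(w)=\|\Pi_\ell\Id_{E^+}\|_2^2$, (\ref{two}) shows that the first term is negligible in (\ref{inherit}). We conclude that
\begin{equation}\label{phi2}
\E_\ell\,\Id_{\cP'}(\ell)\,\E_{w\in Z_\ell}\phi(w)^2\gtrsim\beta^{17}P^{-21/20}|E|^2.
\end{equation}

\subsection{Finding an algebraic curve}
Define a probability measure on $\Z^2$ by
$$
\mathfrak m(\xi)=|\wh{\Id_{E^+}}(\xi)|^2/|E^+|,
$$
and put $\mathfrak m_\ell(\xi)=\mathfrak m(\xi+\ell\Z^2)$. We have $\phi(w)=|E^+|\sum_\xi\mathfrak m(\xi)e(\xi\cdot w)$. By orthogonality on $Z_\ell$, (\ref{phi2}) and $17\delta<1/20$,
\begin{equation}\label{collide}
\sum_{\ell\in\cP'}\sum_\xi\mathfrak m(\xi)\mathfrak m_\ell(\xi)\geq P^{-1/10}.
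\end{equation}
Since $\phi\geq0$, (\ref{good}) gives
\begin{equation}\label{flat}
\mathfrak m_\ell(\xi)\leq\mathfrak m_\ell(0)\leq\beta^{-2}/P\qquad(\ell\in\cP').
\end{equation}

Let $J=\lceil P^{1/2}\rceil$, and choose $\xi,\xi^{(1)},\dots,\xi^{(J)}$ independently according to $\mathfrak m$. Let $Y$ be the number of $\ell\in\cP'$ such that $\xi\equiv\xi^{(j)}\pmod\ell$ for some $j$. By (\ref{flat}), $J\mathfrak m_\ell\leq1$, so $1-(1-\mathfrak m_\ell)^J\geq J\mathfrak m_\ell/2$. Then (\ref{collide}) shows that the expectation of $Y$ is at least $P^{2/5}/2$. Since $Y\leq P$, we have $Y\geq P^{2/5}/4$ with probability at least $P^{-3/5}/4$.

Let $\Omega=\{\xi\in\Z^2:|\xi|_\infty\leq NM\}$. By (\ref{tail}), the probability that one of the chosen points lies outside $\Omega$ is $O(J/N)=o(1/P)$. We can therefore fix $\xi^{(1)},\dots,\xi^{(J)}\in\Omega$ so that
$$
\Xi=\{\xi\in\Omega:Y\geq P^{2/5}/4\}\qquad\text{satisfies}\qquad\mathfrak m(\Xi)\geq1/P.
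$$

We use Siegel's lemma \cite[Lemma 2.9.1]{BG} in the following form. A system of $J$ homogeneous linear equations in $n\geq2J$ unknowns, with integer coefficients bounded by $A\geq1$, has a nonzero integer solution bounded by $nA$.

Put $r=\lceil2\sqrt J\rceil\lesssim P^{1/4}$. There are at least $2J$ monomials in two variables of degree at most $r$. So some nonzero integer polynomial $\Phi$ of degree at most $r$ vanishes at every $\xi^{(j)}$ and satisfies
$$
|\Phi(\xi)|\leq\exp(CP^{1/4}\log N)\qquad(\xi\in\Omega).
$$
For $\xi\in\Xi$, the integer $\Phi(\xi)$ is divisible by at least $P^{2/5}/4$ distinct primes, so it is zero. Factoring $\Phi$ over $\mathbb C$, we find an irreducible curve $V$ of degree at most $r$ with
\begin{equation}\label{curve}
\mathfrak m(V\cap\Omega)\geq\frac1{rP}\geq P^{-3/2}.
\end{equation}

\subsection{The contradiction}
Suppose first that $V$ is a line. Then $V\cap\Omega\subset\xi_*+\Z\eta$ for some $\xi_*\in\Z^2$ and some primitive $\eta$ with $|\eta|_\infty\leq2NM$. Let $\Pi$ be the average over translations by $\Gamma_\eta$, which is the projection onto the frequencies in $\Z\eta$. Since $E$ is sparse, $\Pi\Id_{E^+}\leq9P^{-5}$. Hence
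$$
|E^+|\,\mathfrak m(\xi_*+\Z\eta)=\big\|\Pi\big(e(-\xi_*\cdot z)\Id_{E^+}\big)\big\|_2^2\leq\|\Pi\Id_{E^+}\|_2^2\leq9P^{-5}|E^+|,
$$
contrary to (\ref{curve}).

Suppose next that $V$ is not a line. It then differs from each of its nonzero translates, since otherwise it would contain infinitely many collinear points. By B\'ezout's theorem, a nonzero vector has at most $r^2$ representations as a difference of two points of $V$. The function
$$
v(z)=\sum_{\xi\in V\cap\Omega}\wh{\Id_{E^+}}(\xi)e(\xi\cdot z)
$$
therefore satisfies $\|v\|_4^4\leq(1+r^2)\|v\|_2^4$. Also $\|v\|_2^2=\langle v,\Id_{E^+}\rangle\leq\|v\|_4|E^+|^{3/4}$. It follows that
$$
\mathfrak m(V\cap\Omega)=\frac{\|v\|_2^2}{|E^+|}\leq(1+r^2)^{1/2}|E^+|^{1/2}\lesssim P^{-9/4},
$$
again contrary to (\ref{curve}). This proves Lemma \ref{step}, and with it Proposition \ref{expand}. \qed

\begin{thebibliography}{99}

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

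\bibitem{B} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV-equation}, Geom. Funct. Anal. 3 (1993), 209--262.

\bibitem{GLY} S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. 30 (2023), 1375--1409.

\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. 26 (2024), 875--917.

\bibitem{HB} D. R. Heath-Brown, \emph{The square sieve and consecutive square-free numbers}, Math. Ann. 266 (1984), 251--259.

\bibitem{HV} H. A. Helfgott and A. Venkatesh, \emph{How small must ill-distributed sets be?}, in Analytic Number Theory, Cambridge University Press, 2009.

\bibitem{HL} Y. Hu and X. Li, \emph{Discrete Fourier restriction associated with KdV equations}, Anal. PDE 6 (2013), 859--892.

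\bibitem{HW} K. Hughes and T. D. Wooley, \emph{Discrete restriction for $(x,x^3)$ and related topics}, Int. Math. Res. Not. (2022); arXiv:1911.12262.

\bibitem{LD} X. Lai and Y. Ding, \emph{A note on the discrete Fourier restriction problem}, Proc. Amer. Math. Soc. 146 (2018), 3839--3846.

\bibitem{LW} X. Lai and H. Wu, \emph{An improved estimate for discrete $L^8$ restriction on the cubic curve}, arXiv:2611.32210.

\bibitem{M} D. Maldague, \emph{Sharp $L^9$ and high-amplitude $L^8$ estimates for two-dimensional cubic Weyl sums with general coefficients}, arXiv:2612.07774.

\bibitem{S} W. M. Schmidt, \emph{Equations over Finite Fields: An Elementary Approach}, Lecture Notes in Math. 536, Springer, 1976.

\bibitem{Wa} M. N. Walsh, \emph{The inverse sieve problem in high dimensions}, Duke Math. J. 161 (2012), 2001--2022.

\bibitem{W} T. D. Wooley, \emph{Mean value estimates for odd cubic Weyl sums}, Bull. Lond. Math. Soc. 47 (2015), 946--957.

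\end{thebibliography}

\end{document}
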